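\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{lm}[thry]{Lemma}
\newtheorem{co}[thry]{Corollary}
\newtheorem{dt}[thry]{Definition}
\newtheorem{re}[thry]{Remark}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\cO{{\cal O}}
\def\cK{{\cal K}}
\def\cH{{\cal H}}
\def\cC{{\cal C}}
\def\ga{\mathfrak{a}}
\def\gk{\mathfrak{k}}
\def\pf{\noindent{\bf Proof: }}
\def\qed{\hfill$\blacksquare$\bigskip}

\begin{document}
\title{The generalized K\"ahler structures of a compact complex surface
and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all generalized K\"ahler structures on a compact complex surface
whose two complex structures induce the same orientation. They are parametrized
by a holomorphic Poisson structure, a cohomology class and one function. This
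has two kinds of consequences:
\begin{enumerate}
\item A class VII surface carries such a structure if and only if its canonical
extension $0\to\cK_X\to{\cal A}\to\cO_X\to0$ has a decomposable central term.
In that case every Gauduchon class contains generalized K\"ahler metrics. No
other surface with odd $b_1$ carries one.
\item On a K\"ahlerian surface, the generalized K\"ahler cone of any Poisson
structure with zeros is the whole K\"ahler cone, and all the corresponding
structures are deformations of K\"ahler metrics.
\end{enumerate}
The proof combines the description of the positive cone of a surface, due to
Buchdahl \cite{Bu2} and Teleman \cite{Te}, with Cherrier's solution of the
Hermitian Monge--Amp\`ere equation \cite{Ch}.
\end{abstract}

\section{Introduction}

Let $X$ be a compact connected complex surface with complex structure $I$. A
{\it generalized K\"ahler structure} on $X$ \cite{GHR}, \cite{Gu1} is a pair
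$(g,J)$, where $J$ is a second integrable complex structure, $g$ is Hermitian
for both $I$ and $J$, and the two fundamental forms satisfy
\begin{equation}\label{GK}
d^c_I\omega_I+d^c_J\omega_J=0\ ,\qquad dd^c_I\omega_I=0\ .
\end{equation}
For $J=\pm I$ this is a K\"ahler metric. If $I$ and $J$ induce opposite
orientations they commute, and the surfaces which occur were found by Apostolov
and Gualtieri \cite{AG}. We call the structure {\it even} in the remaining case:
the orientations agree and $J\ne\pm I$. Our subject is the following problem.
\\

{\it Which compact complex surfaces carry even generalized K\"ahler structures,
and what are all these structures?}\\

An even structure determines a holomorphic Poisson structure
$\sigma\in H^0(\cK_X^{-1})\setminus\{0\}$ \cite{AGG}, \cite{Hi1}, and an
{\it angle function} $p$, defined by $\omega_I\wedge\omega_J=p\,\omega_I^2$.
The zero divisor of $\sigma$ decomposes as $D=D_++D_-$, with $p=\pm1$ on
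$D_\pm$. We will see that $p$ is the same thing as a Hermitian metric on the
line bundle $\cO(D_+-D_-)$.

We answer the question completely. The answer has two parts.

\begin{enumerate}
\item {\it Surfaces with odd $b_1$} (Theorems \ref{odd} and \ref{class}).

{\it Even generalized K\"ahler structures are in bijection with triples
consisting of an ordered pair $(D_+,D_-)$ of disjoint non-zero effective
divisors with anticanonical sum, the Aeppli class of a Gauduchon metric, and a
Hermitian metric on $\cO(D_+-D_-)$.} The class and the metric are arbitrary.

So these structures exist exactly on the surfaces with a disconnected
anticanonical divisor. These are also the class VII surfaces whose canonical
extension, in the sense of \cite{Te}, is a sum of two line bundles.

That the divisor must be disconnected goes back to Apostolov \cite{Ap}; see also
\cite{Dl}, \cite{FP}. Existence was known on diagonal Hopf surfaces (see
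\cite{SU}), on hyperbolic and on certain parabolic Inoue surfaces, together with
small deformations, by the twistor construction of Fujiki and Pontecorvo
\cite{FP}, and on blow-ups at non-degenerate zeros of $\sigma$ \cite{CG}. Our
proof covers all parabolic Inoue surfaces, all iterated blow-ups along the
divisor, and all Gauduchon classes, and it finds every structure.

\item {\it Surfaces with even $b_1$} (Theorem \ref{even} and its corollaries).

{\it Suppose that $\sigma$ has zeros, and put
$\mu=\frac12\sigma^{-1}\wedge\bar\sigma^{-1}$. Up to the sign of $J$, the
structures with Poisson structure $\sigma$ are in bijection with the K\"ahler
forms $\kappa$ satisfying $\kappa^2<4\mu$ pointwise. The bijection preserves
Aeppli classes, and every K\"ahler class occurs.} There is a similar statement
when $\sigma$ has no zeros.

Here existence was known by deformation of a K\"ahler metric \cite{Hi2},
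\cite{Go}, \cite{Gu2}. That method requires $\sigma$ to be small with respect to
the K\"ahler class. The toric case was treated in \cite{Bo}, and the case without
zeros was studied by parabolic methods in \cite{AS}. Our theorem needs no
smallness and no symmetry. In particular it computes, for surfaces, the
generalized K\"ahler cone considered in \cite{GS}.
\end{enumerate}

The method is as follows. Once $\sigma$ and $p$ are fixed, (\ref{GK}) becomes a
linear equation for $\omega_I$ together with a Monge--Amp\`ere equation. The
linear equation is solved by Dolbeault theory, and its solution can be made
positive by Buchdahl's criterion. The Monge--Amp\`ere equation imposes one
numerical condition, on the total volume. When $b_1$ is odd this condition can
always be met by a translation along the line of exact classes, a device we take
from \cite{Te}.

The description of bihermitian metrics by three closed 2-forms, recalled in
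Section 3, is due to Apostolov, Gauduchon and Grantcharov \cite{AGG}. Prescribing
the angle function is a form of the generalized Calabi problem studied in
\cite{AS}. To our knowledge, the reduction to a scalar equation on the fixed
surface $(X,I)$ and the resulting classification are new.

We do not use the global spherical shell conjecture, a proof of which has
recently been announced \cite{OA}, \cite{Li}. We also do not treat bihermitian
metrics that are not conformal to generalized K\"ahler ones. These exist only for
odd $b_1$ \cite{AGG}, and we refer to \cite{ABD} for them.

\section{The positive cone and the Monge--Amp\`ere equation}

We write $d^c=i(\bar\partial-\partial)$. Standard facts on surfaces are taken
from \cite{BHPV}. Following \cite{Te}, let $\cH(X)$ be the space of real
$dd^c$-closed $(1,1)$-forms modulo $dd^c\,{\cal C}^\infty(X,\R)$, with the
intersection form $[\varphi]\cdot[\varphi']=\int_X\varphi\wedge\varphi'$. The
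{\it positive cone} $\cH_+(X)$ consists of the classes of Gauduchon metrics. A
{\it negative curve} is an irreducible curve $C$ with $C^2<0$.

\begin{thry}\label{Bu} {\rm\cite{Bu2}} Let $\omega_0$ be a Gauduchon form. A
class $h\in\cH(X)$ lies in $\cH_+(X)$ if and only if $h^2>0$,
$h\cdot[\omega_0]>0$, and $h\cdot C>0$ for every negative curve $C$.
\end{thry}

\begin{thry}\label{Te} {\rm\cite[Section 2]{Te}} Suppose that $b_1(X)$ is odd.
The $d$-exact real $(1,1)$-forms span a line in $\cH(X)$. This line has a
generator $\gamma_0$ with the following property: $h\in\cH_+(X)$ if and only if
$h^2>0$, $h\cdot\gamma_0>0$, and $h\cdot C>0$ for every negative curve $C$.
\end{thry}

We will also use Cherrier's theorem \cite{Ch} (see \cite{TW} for all
dimensions). For a Hermitian form $\omega_0$ and a smooth volume form $\nu$ on
$X$, there are a smooth function $u$ and a constant $\lambda>0$ such that
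$\omega_0+dd^cu>0$ and $(\omega_0+dd^cu)^2=\lambda\nu$.

\begin{pr}\label{MA} Let $[\varphi]\in\cH_+(X)$ and let $\nu$ be a smooth volume
form with $\int_X\nu=[\varphi]^2$. The class $[\varphi]$ contains exactly one
positive form $\omega$ with $\omega^2=\nu$. For a continuous (respectively
smooth) family of such pairs $(\varphi,\nu)$, the solutions form a continuous
(respectively smooth) family.
\end{pr}
\pf Apply Cherrier's theorem to a positive representative of $[\varphi]$. Since
$\int_X\omega^2=[\varphi]^2$, the constant $\lambda$ is $1$. If $\omega$ and
$\omega'=\omega+dd^cu$ are two solutions, then $(\omega+\omega')\wedge dd^cu=0$,
so $u$ is constant by the maximum principle.

The linearization $u\mapsto2\omega\wedge dd^cu$ is elliptic of index $0$, and its
kernel consists of the constants. Since $dd^c\omega=0$, its image lies in the
space of 4-forms of integral zero. So it is an isomorphism from
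${\cal C}^{k+2,\alpha}/\R$ onto the ${\cal C}^{k,\alpha}$ forms of integral zero,
for every $k$. The last assertion follows from the implicit function theorem and
uniqueness.
\qed

The Aeppli space $H_A^{1,1}(X,\R)$ is the space of real $dd^c$-closed
$(1,1)$-forms modulo the forms $\partial b+\bar\partial\bar b$, with $b$ of type
$(0,1)$. It is a finite dimensional quotient of $\cH(X)$. Aeppli classes can be
paired with curves and with closed $(1,1)$-forms. There is also a well defined
$\R$-linear map
$$\delta:H^{1,1}_A(X,\R)\to H^1(X,\cK_X)\ ,\qquad
\delta[\varphi]=[\partial\varphi]\ .$$

The following construction will be used several times. Let $\beta$ be a
$(2,0)$-form such that $\bar\beta$ is $\bar\partial$-exact. Choose $b$ with
$\bar\partial b=\bar\beta$, depending linearly and continuously on $\bar\beta$
(use the Green operator of a fixed metric). Put
$\psi_\beta=\partial b+\bar\partial\bar b$. This is a real $(1,1)$-form with zero
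Aeppli class, and
\begin{equation}\label{psi}
\psi_\beta+\beta+\bar\beta=d(b+\bar b)\ ,\qquad
\partial\psi_\beta=-\bar\partial\beta\ .
\end{equation}

Suppose now that $b_1(X)$ is odd. Fix a representative $\gamma=d(a+\bar a)$ of
$\gamma_0$, where $a$ is a $\bar\partial$-closed $(0,1)$-form. Thus $\gamma$ has
zero Aeppli class. Put
$$\cC(X)=\{\ga\in H^{1,1}_A(X,\R)\ |\ \ga\cdot\gamma_0>0,\ \ga\cdot C>0
\hbox{ for every negative curve }C\}\ .$$
There are only finitely many negative curves \cite[Section 3]{Te}, so this is an
open polyhedral cone.

\begin{lm}\label{shift} Let $b_1(X)$ be odd and let $\varphi$ represent a class
$\ga\in\cC(X)$.
\begin{enumerate}
\item For every $v>0$ there is a unique $t\in\R$ with $[\varphi+t\gamma]^2=v$,
and then $[\varphi+t\gamma]\in\cH_+(X)$. In particular $\cC(X)$ is the set of
Aeppli classes of Gauduchon metrics.
\item $\delta\ga\ne0$.
\end{enumerate}
\end{lm}
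\pf One has $[\varphi+t\gamma]^2=[\varphi]^2+2t\,\ga\cdot\gamma_0$. Adding
$t\gamma$ does not change the pairings with $\gamma_0$ and with curves. So 1.\
follows from Theorem \ref{Te}.

By Stokes' theorem, $\ga\cdot\gamma_0=-2\Re\int_X\partial\varphi\wedge a$. Since
$\bar\partial a=0$, this vanishes when $\partial\varphi$ is
$\bar\partial$-exact. This proves 2.
\qed

\section{Angle functions and anticanonical divisors}

Let $g$ be a Hermitian metric on $X$, with fundamental form $\omega=\omega_I$.
Orthogonal almost complex structures $J$ inducing the given orientation
correspond to self-dual forms $\omega_J$ with $\omega_J^2=\omega^2$. Fix such a
$J$, define $p$ by $\omega\wedge\omega_J=p\,\omega^2$, and let $U=\{|p|<1\}$.

On $U$ put $s=\sqrt{1-p^2}$, and let $\Omega$ be the unique form of type $(2,0)$
for $I$ with
\begin{equation}\label{omJ}
\omega_J=p\,\omega+(1-p^2)\Re\Omega\ .
\end{equation}
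The forms $e_1=\omega$, $e_2=s\Re\Omega$, $e_3=s\Im\Omega$ are an orthogonal
frame of $\Lambda^+$, with $e_i^2=\omega^2$. In particular
\begin{equation}\label{vol}
\omega^2=(1-p^2)\,\mu\ ,\qquad\hbox{where }\
\mu=(\Re\Omega)^2=\tfrac12\,\Omega\wedge\bar\Omega\ .
\end{equation}
A rotation about $e_3$ takes this frame to $(\omega_J,\ -se_1+pe_2,\ e_3)$.
Rotations of $\Lambda^+$ are induced by $SO(4)$. Hence
\begin{equation}\label{OmJ}
\Omega_J=(p\Re\Omega-\omega)+i\Im\Omega
\end{equation}
is a nowhere vanishing form of type $(2,0)$ for $J$. The two fundamental forms
are
\begin{equation}\label{sym}
\omega=p\Re\Omega-\Re\Omega_J\ ,\qquad \omega_J=\Re\Omega-p\Re\Omega_J\ .
\end{equation}

The next lemma is a form of a result of \cite{AGG}; see also \cite{Hi2}. We
include a short proof.

\begin{lm}\label{closed} The following are equivalent on $U$.
\begin{enumerate}
\item $J$ is integrable and {\rm(\ref{GK})} holds.
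\item $d\Omega=d\Omega_J=0$.
\item $d\Omega=0$ and $d\omega=dp\wedge\Re\Omega$.
\end{enumerate}
\end{lm}
\pf The equivalence of 2.\ and 3.\ is clear from (\ref{OmJ}). Condition 2.\
implies that $J$ is integrable, because $\Omega_J$ is then a closed nowhere
vanishing $(2,0)$-form. So we may assume that $J$ is integrable.

Identify 3-forms with vectors by $v\mapsto\iota_v\omega^2$, and let $I$ and $J$
act on 3-forms in this way. If $\tau$ is of type $(2,1)$ for $I$, then
$I\Re\tau=\Im\tau$, and likewise for $J$. In particular $d^c_I\omega=I\,d\omega$
and $d^c_J\omega_J=J\,d\omega_J$.

Put $\zeta=\Im\Omega=\Im\Omega_J$. The forms $d\Omega$ and $dp\wedge\Omega$ are
of type $(2,1)$ for $I$. The forms $d\Omega_J$ and $dp\wedge\Omega_J$ are of type
$(2,1)$ for $J$. Therefore
$$d\Re\Omega=-I\,d\zeta\ ,\qquad d\Re\Omega_J=-J\,d\zeta\ ,$$
$$I(dp\wedge\Re\Omega)=J(dp\wedge\Re\Omega_J)=dp\wedge\zeta\ .$$
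Differentiating (\ref{sym}) gives
$$d^c_I\omega=dp\wedge\zeta+p\,d\zeta+IJ\,d\zeta\ ,\qquad
d^c_J\omega_J=-dp\wedge\zeta-p\,d\zeta-JI\,d\zeta\ .$$
The sum of these two forms is $[I,J]\,d\zeta$. Since $IJ+JI=-2p$, one has
$[I,J]^2=-4(1-p^2)$, so $[I,J]$ is invertible on $U$.

The first equation in (\ref{GK}) is thus equivalent to $d\zeta=0$, hence to 2.
When it holds, $d^c_I\omega=dp\wedge\zeta$ is closed, which is the second
equation.
\qed

For $\sigma\in H^0(\cK_X^{-1})\setminus\{0\}$ we denote by $D$ its zero divisor,
by $\Omega=\sigma^{-1}$ the dual meromorphic 2-form, and by $\mu$ the volume form
$\frac12\Omega\wedge\bar\Omega$ on $X\setminus D$.

\begin{dt} A smooth real function $p$ on $X$ is {\rm admissible} for $\sigma$ if
$(1-p^2)\mu$ extends to a smooth positive volume form on $X$.
\end{dt}

An admissible function satisfies $|p|<1$ outside $D$ and $|p|=1$ on $D$. So it
gives a decomposition $D=D_++D_-$ into disjoint, possibly empty, divisors with
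$p=\pm1$ on $D_\pm$.

Let $s_\pm$ be the canonical sections of $\cO(D_\pm)$. The formula
\begin{equation}\label{metric}
\frac{1-p}{1+p}=\left|\frac{s_+}{s_-}\right|_h^2
\end{equation}
is a bijection between the admissible functions with given $(D_+,D_-)$ and the
smooth Hermitian metrics $h$ on $\cO(D_+-D_-)$. Indeed, near $D_\pm$
admissibility says that $1\mp p$ is the product of a smooth positive function and
the squared modulus of a local equation of $D_\pm$. This description also shows
that the admissible functions with given $(D_+,D_-)$ form a convex set.

In a chart where $\sigma=f\,\partial_1\wedge\partial_2$, one has $1-p^2=|f|^2w$
with $w$ smooth and positive. Hence $(1-p^2)\Omega$ is smooth on $X$, and
$(p\mp1)\Omega$ is smooth near $D_\pm$. It follows that
$$\tau_p=dp\wedge\Omega=\bar\partial(p\,\Omega)$$
extends from $X\setminus D$ to a smooth closed $(2,1)$-form on $X$.

\begin{lm}\label{tau} The class $[\tau_p]\in H^1(X,\cK_X)$ depends only on
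$(\sigma,D_+,D_-)$. It vanishes if and only if $D_+$ or $D_-$ is empty.
\end{lm}
\pf If $p$ and $p'$ give the same decomposition, then $(p-p')\Omega$ is smooth.
This proves the first assertion. If $p$ equals a constant $c$ on $D$, then
$\tau_p=\bar\partial((p-c)\Omega)$ with $(p-c)\Omega$ smooth.

Conversely, let $\tau_p=\bar\partial\beta$ with $\beta$ a smooth $(2,0)$-form.
The function $p-\beta/\Omega$ is smooth on $X$ and holomorphic outside $D$. So it
is holomorphic on $X$, hence constant. On $D$ it equals $p$.
\qed

\begin{thry}\label{red} Every even generalized K\"ahler structure on $X$
determines a section $\sigma\in H^0(\cK_X^{-1})\setminus\{0\}$ for which its
angle function $p$ is admissible. Given $\sigma$ and an admissible $p$, the map
$(g,J)\mapsto[\omega]$ is a bijection from the set of structures with these data
onto
$$\Big\{[\varphi]\in\cH_+(X)\ \Big|\ \partial\varphi=\tfrac12\tau_p\ ,\quad
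[\varphi]^2=\int_X(1-p^2)\mu\Big\}\ .$$
\end{thry}
\pf Let $(g,J)$ be an even structure. The set $U$ is not empty, and $\Omega$ is
holomorphic on $U$ by Lemma \ref{closed}. By (\ref{vol}), the section
$\sigma=\Omega^{-1}$ has $g$-norm a constant multiple of $\sqrt{1-p^2}$. So it
extends continuously by zero to $X$. By Rad\'o's theorem the extension is
holomorphic, and $U=X\setminus D$.

Equation (\ref{vol}) shows that $p$ is admissible, and Lemma \ref{closed} gives
$d\omega=\Re\tau_p$. Thus
\begin{equation}\label{system}
\partial\omega=\tfrac12\tau_p\ ,\qquad\omega^2=(1-p^2)\mu\ .
\end{equation}
The structure $J$ is recovered from $(\sigma,p,\omega)$ by (\ref{omJ}).

Conversely, let $p$ be admissible for $\sigma$, and let $\omega$ be a positive
$(1,1)$-form satisfying (\ref{system}). Define $\omega_J$ by (\ref{omJ}). This
form is smooth {\it on all of} $X$ and self-dual for the metric of $\omega$.
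Moreover
$$\omega_J^2=p^2\omega^2+(1-p^2)^2\mu=\omega^2\ .$$
So it defines a smooth orthogonal almost complex structure $J$ on $X$, inducing
the given orientation, with associated data $p$ and $\Omega$. By Lemma
\ref{closed}, $J$ is integrable and (\ref{GK}) holds on $X\setminus D$. Both
properties extend to $X$ by continuity.

The structures with data $(\sigma,p)$ therefore correspond to the positive
solutions of (\ref{system}). The first equation of (\ref{system}) implies
$dd^c\omega=0$, and it depends only on the class of $\omega$ in $\cH(X)$. By
Proposition \ref{MA}, a class in $\cH_+(X)$ contains a positive solution of the
second equation exactly when its square is $\int_X(1-p^2)\mu$, and this solution
is unique.
\qed

\section{Applications}

\subsection{Non-K\"ahlerian surfaces and the canonical extension}

Let $X$ be a surface with odd $b_1$ which has a non-zero effective anticanonical
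divisor. All its plurigenera vanish, so it belongs to class VII. Then
$$H^2(X,\cO_X)=0\ ,\qquad H^1(X,\cK_X)\simeq\C\ ,$$
and the intersection form on $H^2(X,\R)$ is negative definite.

\begin{thry}\label{odd} Let $X$ be a compact complex surface with $b_1(X)$ odd.
Associate to an even generalized K\"ahler structure the divisors $D_\pm$, the
Aeppli class $\ga$ of $\omega_I$, and the metric $h$ defined by
{\rm(\ref{metric})}. This is a bijection onto the set of all
$(D_+,D_-,\ga,h)$ such that
\begin{enumerate}
\item $D_+$ and $D_-$ are disjoint non-zero effective divisors with
$\cO(D_++D_-)\simeq\cK_X^{-1}$,
\item $\ga\in\cC(X)$,
\item $h$ is a Hermitian metric on $\cO(D_+-D_-)$.
\end{enumerate}
For fixed $(D_+,D_-)$ the bijection is a homeomorphism in the ${\cal C}^\infty$
topology. In particular the corresponding space of structures is contractible.
\end{thry}
\pf For an even structure, $\omega$ is Gauduchon, so $\ga\in\cC(X)$. By
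(\ref{system}) and Lemma \ref{shift},
\begin{equation}\label{norm}
[\tau_p]=2\,\delta\ga\ne0\ .
\end{equation}
By Lemma \ref{tau}, both $D_+$ and $D_-$ are non-empty. So the map takes values
in the stated set.\\

{\it Existence.} Let $(D_+,D_-,\ga,h)$ be given, and define $p$ by
(\ref{metric}). Then $X$ is of class VII. The sections of $\cK_X^{-1}$ with
divisor $D_++D_-$ form a $\C^*$-orbit, and $p$ is admissible for each of them.

Replacing $\sigma$ by $\lambda\sigma$ divides $\tau_p$ by $\lambda$. The classes
$[\tau_p]$ and $\delta\ga$ are non-zero elements of the complex line
$H^1(X,\cK_X)$, by Lemmas \ref{tau} and \ref{shift}. Hence exactly one $\sigma$
in the orbit satisfies (\ref{norm}). We fix this $\sigma$.

Choose a representative $\varphi$ of $\ga$. By (\ref{norm}) there is a smooth
$(2,0)$-form $\beta$ with
$$\tfrac12\tau_p-\partial\varphi=\bar\partial\beta\ .$$
Since $H^2(X,\cO_X)=0$, the form $\psi_\beta$ is defined. For $t\in\R$ put
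$$\varphi_t=\varphi-\psi_\beta+t\gamma\ .$$
This form represents $\ga$, and $\partial\varphi_t=\frac12\tau_p$ by
(\ref{psi}). By Lemma \ref{shift} there is a unique $t$ with
$[\varphi_t]^2=\int_X(1-p^2)\mu$, and for this value $[\varphi_t]\in\cH_+(X)$.
Theorem \ref{red} gives a structure with the prescribed data.\\

{\it Uniqueness.} Two structures with the same data have the same $p$. They also
have the same $\sigma$, by (\ref{norm}). By (\ref{system}), the difference
$\omega'-\omega$ of their fundamental forms is closed.

This difference has zero Aeppli class, so $\int_X(\omega'-\omega)^2=0$. Since
the intersection form is negative definite, $\omega'-\omega$ is exact. By Theorem
\ref{Te}, $[\omega']=[\omega]+t\gamma_0$ in $\cH(X)$ for some $t$. The two forms
have the same volume and $[\omega]\cdot\gamma_0>0$, so $t=0$. By Theorem
\ref{red} the two structures coincide.\\

{\it Continuity.} For fixed $(D_+,D_-)$, the data $\sigma$, $\ga$ and $h$ depend
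continuously on $(g,J)$. In the other direction, take $\varphi$ to depend
linearly on $\ga$, and obtain $\beta$ from the Green operator of a fixed metric.
Then $\sigma$, $\beta$ and $t$ depend continuously on $(\ga,h)$. So do $\omega$
and $\omega_J$, by Proposition \ref{MA} and (\ref{omJ}). Finally, $\cC(X)$ and
the space of metrics $h$ are convex.
\qed

Recall from \cite[Section 4.2]{Te} that the {\it canonical extension} of a class
VII surface is the non-trivial extension
$$0\to\cK_X\to{\cal A}\to\cO_X\to0\ ,$$
which is unique up to scale.

\begin{thry}\label{class} For a compact complex surface $X$ with $b_1(X)$ odd,
the following are equivalent.
\begin{enumerate}
\item $X$ carries an even generalized K\"ahler structure.
\item Every Gauduchon metric on $X$ is Aeppli cohomologous to the metric of an
even generalized K\"ahler structure.
\item $X$ has a disconnected anticanonical divisor.
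\item $X$ is of class VII and ${\cal A}$ is a direct sum of two line bundles.
\item $X$ is obtained from a hyperbolic Inoue surface, a parabolic Inoue surface,
or a Hopf surface with a disconnected anticanonical divisor, by a (possibly
empty) sequence of blow-ups. Each centre lies on the disconnected anticanonical
divisor of the preceding surface.
\end{enumerate}
\end{thry}
\pf The equivalence of 1., 2.\ and 3.\ follows from Theorem \ref{odd}.\\

3.\ $\Leftrightarrow$ 4. Let $D=D_++D_-$ be anticanonical, with $D_\pm$ disjoint
and non-zero. The Koszul complex of $(s_+,s_-)$ is an exact sequence
$$0\to\cK_X\to\cO(-D_+)\oplus\cO(-D_-)\to\cO_X\to0\ .$$
It does not split, since its central term has no sections. This is the argument
given in \cite{Te} for hyperbolic Inoue surfaces.

Conversely, let ${\cal A}={\cal M}_1\oplus{\cal M}_2$. The surjection onto
$\cO_X$ is given by sections $t_i$ of ${\cal M}_i^{-1}$ with no common zero. Each
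$t_i$ has a zero, since otherwise it would split the extension. So neither
vanishes identically. Their divisors are disjoint and non-zero, and their sum is
anticanonical because ${\cal M}_1\otimes{\cal M}_2\simeq\cK_X$.\\

3.\ $\Leftrightarrow$ 5. Let $\pi:X\to Y$ be the blow-up of a point $y$, with
exceptional curve $E$. The anticanonical divisors of $X$ are the divisors
$\pi^*D'-E$, where $D'$ is an anticanonical divisor of $Y$ through $y$. The two
divisors have the same number of connected components. Indeed, $\pi$ maps one
homeomorphically onto the other if $D'$ is smooth at $y$. Otherwise the support
of $\pi^*D'-E$ is $\pi^{-1}(D')$. So we may assume that $X$ is minimal.

Suppose that $X$ satisfies 3. If $b_2(X)=0$, then $X$ is a class VII surface
containing a curve, hence a Hopf surface. Suppose $b_2(X)>0$. Each of $D_\pm$ has
trivial dualizing sheaf, so $h^1(\cO_{D_\pm})\geq1$. By Nakamura's results
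\cite{Na}, as used in \cite[Section 4.2]{Te}, each of them contains an elliptic
curve or a cycle of rational curves, and therefore $X$ is a hyperbolic or a
parabolic Inoue surface.

Conversely, on a hyperbolic Inoue surface the sum of the two cycles is
anticanonical. On a parabolic Inoue surface the sum of the cycle and the elliptic
curve is anticanonical \cite{Na}. In both cases the two summands are disjoint.
\qed

\begin{re}{\rm Among primary Hopf surfaces, those occurring in 5.\ are exactly
the diagonal ones. In Theorem \ref{odd} the Poisson structure is not a free
parameter: (\ref{norm}) fixes its phase and its size. On the other hand the areas
of the negative curves can be prescribed subject only to the linear inequalities
defining $\cC(X)$.}
\end{re}

\subsection{K\"ahlerian surfaces and the generalized K\"ahler cone}

Let now $b_1(X)$ be even. Then $X$ is K\"ahlerian \cite{Bu1}, \cite{La}, and the
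$\partial\bar\partial$-lemma gives $H^{1,1}_A(X,\R)\simeq H^{1,1}(X,\R)$ and
$\delta=0$. By (\ref{system}) and Lemma \ref{tau}, the angle function of an even
structure is constant on $D$.

For an admissible function $p$ which is constant on $D$, define
$$c=c(p)=\left\{\begin{array}{ll}
\hbox{the value $\pm1$ of $p$ on $D$}&\hbox{if }D\ne\emptyset\ ,\\[1mm]
\int_Xp\,\mu\big/\int_X\mu&\hbox{if }D=\emptyset\ .\end{array}\right.$$
The $(2,0)$-form $\beta=\frac12(c-p)\Omega$ is smooth on $X$, and $\bar\beta$ is
$\bar\partial$-exact. For $D\ne\emptyset$ this holds because $H^2(X,\cO_X)=0$.
For $D=\emptyset$ it follows from Serre duality, since
$\int_X\bar\beta\wedge\Omega=0$. We also have
\begin{equation}\label{beta}
\bar\partial\beta=-\tfrac12\tau_p\ ,\qquad
(\beta+\bar\beta)^2=(c-p)^2\mu\ .
\end{equation}

\begin{thry}\label{even} Let $X$ be a compact complex surface with $b_1(X)$ even,
and let $\sigma\in H^0(\cK_X^{-1})\setminus\{0\}$. Associate to an even
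generalized K\"ahler structure with Poisson structure $\sigma$ its angle function
$p$ and the Aeppli class $\gk$ of $\omega_I$. This is a bijection onto the set of
pairs $(p,\gk)$ such that $p$ is admissible and constant on $D$, $\gk$ is a
K\"ahler class, and
\begin{equation}\label{kvol}
\gk^2=\int_X(1-2cp+c^2)\,\mu\ .
\end{equation}
\end{thry}
\pf Fix an admissible $p$ which is constant on $D$. By (\ref{psi}) and
(\ref{beta}), the real $(1,1)$-forms $\varphi$ with
$\partial\varphi=\frac12\tau_p$ are exactly the forms
$$\varphi=\kappa+\psi_\beta\ ,\qquad\hbox{with $\kappa$ a closed real
$(1,1)$-form}\ .$$
By the $\partial\bar\partial$-lemma, $[\varphi]\in\cH(X)$ determines and is
determined by the class $\gk$ of $\kappa$. This is also the Aeppli class of
$\varphi$.

By (\ref{psi}), the form $\varphi+\beta+\bar\beta$ is closed and cohomologous to
$\kappa$. Taking squares and using (\ref{beta}), we get
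$$\gk^2=[\varphi]^2+\int_X(c-p)^2\mu\ .$$
So the condition $[\varphi]^2=\int_X(1-p^2)\mu$ of Theorem \ref{red} is
equivalent to (\ref{kvol}). When it holds, $[\varphi]^2$ and $\gk^2$ are both
positive.

The forms $\varphi$ and $\kappa$ have the same pairings with curves and with a
K\"ahler form $\omega_0$. Assuming (\ref{kvol}), Theorem \ref{Bu} shows that
$[\varphi]\in\cH_+(X)$ if and only if $[\kappa]\in\cH_+(X)$. The latter means
that $\gk$ is a K\"ahler class. The result now follows from Theorem \ref{red}.
\qed

Replacing $J$ by $-J$ changes the signs of $\sigma$ and $p$. So when
$D\ne\emptyset$ it suffices to consider the case $c=1$.

\begin{co}\label{cone} Let $b_1(X)$ be even and let $\sigma\ne0$ be a holomorphic
Poisson structure with $D\ne\emptyset$. Consider the even generalized K\"ahler
structures with Poisson structure $\sigma$ and with $J=I$ along $D$.
\begin{enumerate}
\item They are in bijection with the K\"ahler forms $\kappa$ such that
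$\kappa^2<4\mu$ on $X\setminus D$. The structure attached to $\kappa$ has class
$[\kappa]$ and angle function $p=1-\kappa^2/2\mu$.
\item Their classes fill the whole K\"ahler cone of $X$.
\item Each of them is the value at $t=1$ of a smooth path of generalized K\"ahler
structures with Poisson structures $t\sigma$ and constant class, whose value at
$t=0$ is the K\"ahler metric $\kappa$ of 1.
\end{enumerate}
\end{co}
\pf 1. The map $p\mapsto\nu=2(1-p)\mu$ is a bijection from the admissible
functions equal to $1$ on $D$ onto the smooth volume forms $\nu$ with $\nu<4\mu$.
Condition (\ref{kvol}) reads $\gk^2=\int_X\nu$. By Proposition \ref{MA}, such
pairs $(\gk,\nu)$ correspond to the K\"ahler forms $\kappa\in\gk$ with
$\kappa^2=\nu$.\\

2. Fix a smooth volume form $\nu_0$, and put $f=\nu_0/\mu$. This is a smooth
non-negative function on $X$. For $r>0$ the smooth volume form
$$\nu_r=\frac{4r\,\nu_0}{1+rf}$$
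satisfies $\nu_r<4\mu$. Its integral is continuous in $r$, and increases from $0$
to $4\int_{X\setminus D}\mu$. The last integral is infinite, because $|z|^{-2}$
is not locally integrable on $\C$. So $\int_X\nu_r=\gk^2$ for some $r$, whatever
the K\"ahler class $\gk$.\\

3. For $0<t\leq1$ the function $p_t=1-t^2(1-p)$ is admissible for $t\sigma$. The
data $(t\sigma,p_t,\gk)$ satisfy (\ref{kvol}), and the associated $(2,0)$-form is
$t\beta$. The corresponding metric $\omega_t$ is the positive solution of
$$\omega_t\in[\kappa+t\psi_\beta]\ ,\qquad\omega_t^2=(1-p)(1+p_t)\,\mu\ .$$
These data are smooth on $[0,1]$, and at $t=0$ the solution is $\kappa$. By
Proposition \ref{MA} the family $\omega_t$ is smooth on $[0,1]$. So is
$$\omega_{J_t}=p_t\,\omega_t+t(1-p)(1+p_t)\Re\Omega\ ,$$
which equals $\kappa$ at $t=0$.
\qed

Finally we show that the cohomological data determine the second complex
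structure. The flow used in the proof is Joyce's construction; see \cite{AGG},
\cite{Hi2}.

\begin{co}\label{ham} Let $b_1(X)$ be even, and let $(g_0,J_0)$, $(g_1,J_1)$ be
even generalized K\"ahler structures with the same $\sigma$, $c$ and $\gk$. They
are joined by a smooth path $(g_t,J_t)$ of structures with these data. Moreover
$J_t=(\phi_t)_*J_0$ for an isotopy $\phi_t$ of $X$ which is Hamiltonian with
respect to $\Im\Omega$.
\end{co}
\pf The functions $p_t=(1-t)p_0+tp_1$ are admissible, have the same $c$, and
satisfy (\ref{kvol}). Theorem \ref{even} and Proposition \ref{MA} give the path.

The smooth closed forms $F_t=\omega_t+(c-p_t)\Re\Omega$ all represent $\gk$. By
(\ref{OmJ}),
$$\Omega_{J_t}=c\Re\Omega-F_t+i\Im\Omega\ .$$
Differentiating $\Omega_{J_t}^2=0$ gives $\dot F_t\wedge\Omega_{J_t}=0$. So the
exact real form $\dot F_t$ is of type $(1,1)$ for $J_t$. The surface $(X,J_t)$
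has even $b_1$, hence $\dot F_t=dd^c_{J_t}u_t$. Normalized to have mean zero,
$u_t$ is smooth in $t$ by elliptic regularity.

Define $V_t$ by $\iota_{V_t}\Im\Omega=du_t$. This vector field is obtained by
contracting $du_t$ with $\sigma$ and $\bar\sigma$, so it is smooth on $X$ and
vanishes on $D$. The form $\iota_{V_t}\Omega_{J_t}$ is of type $(1,0)$ for $J_t$
and has imaginary part $du_t$. So it equals $2i\,\partial_{J_t}u_t$, and
$${\cal L}_{V_t}\Omega_{J_t}=-dd^c_{J_t}u_t=-\dot F_t=
\frac{d}{dt}\Omega_{J_t}\ .$$
The flow $\phi_t$ of $-V_t$ therefore satisfies
$\phi_t^*\Omega_{J_t}=\Omega_{J_0}$ on $X\setminus D$. Hence
$J_t=(\phi_t)_*J_0$ on $X$.
\qed

\begin{thebibliography}{BHPV}

\bibitem[Ap]{Ap} V. Apostolov, {\it Bihermitian surfaces with odd first Betti
number}, Math. Z. 238 (2001).

\bibitem[ABD]{ABD} V. Apostolov, M. Bailey, G. Dloussky, {\it From locally
conformally K\"ahler to bi-Hermitian structures on non-K\"ahler complex
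surfaces}, Math. Res. Lett. 22 (2015).

\bibitem[AGG]{AGG} V. Apostolov, P. Gauduchon, G. Grantcharov, {\it Bihermitian
structures on complex surfaces}, Proc. London Math. Soc. 79 (1999).

\bibitem[AG]{AG} V. Apostolov, M. Gualtieri, {\it Generalized K\"ahler manifolds,
commuting complex structures, and split tangent bundles}, Comm. Math. Phys. 271
(2007).

\bibitem[AS]{AS} V. Apostolov, J. Streets, {\it The nondegenerate generalized
K\"ahler Calabi--Yau problem}, J. Reine Angew. Math. 777 (2021).

\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, {\it Compact
complex surfaces}, 2nd edition, Springer, 2004.

\bibitem[Bo]{Bo} L. Boulanger, {\it Toric generalized K\"ahler structures},
J. Symplectic Geom. 17 (2019).

\bibitem[Bu1]{Bu1} N. Buchdahl, {\it On compact K\"ahler surfaces}, Ann. Inst.
Fourier 49 (1999).

\bibitem[Bu2]{Bu2} N. Buchdahl, {\it A Nakai--Moishezon criterion for
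non-K\"ahler surfaces}, Ann. Inst. Fourier 50 (2000).

\bibitem[CG]{CG} G. Cavalcanti, M. Gualtieri, {\it Blowing up generalized
K\"ahler 4-manifolds}, Bull. Braz. Math. Soc. 42 (2011).

\bibitem[Ch]{Ch} P. Cherrier, {\it \'Equations de Monge--Amp\`ere sur les
vari\'et\'es hermitiennes compactes}, Bull. Sci. Math. 111 (1987).

\bibitem[Dl]{Dl} G. Dloussky, {\it On surfaces of class VII$_0^+$ with
numerically anticanonical divisor}, Amer. J. Math. 128 (2006).

\bibitem[FP]{FP} A. Fujiki, M. Pontecorvo, {\it Anti-self-dual bihermitian
structures on Inoue surfaces}, J. Differential Geom. 85 (2010).

\bibitem[GHR]{GHR} S. J. Gates, C. M. Hull, M. Ro\v cek, {\it Twisted multiplets
and new supersymmetric nonlinear $\sigma$-models}, Nuclear Phys. B 248 (1984).

\bibitem[GS]{GS} M. Gibson, J. Streets, {\it Deformation classes in generalized
K\"ahler geometry}, Complex Manifolds 7 (2020).

\bibitem[Go]{Go} R. Goto, {\it Unobstructed K-deformations of generalized complex
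structures and bi-Hermitian structures}, Adv. Math. 231 (2012).

\bibitem[Gu1]{Gu1} M. Gualtieri, {\it Generalized K\"ahler geometry}, Comm. Math.
Phys. 331 (2014).

\bibitem[Gu2]{Gu2} M. Gualtieri, {\it Branes on Poisson varieties}, in: The many
facets of geometry, Oxford Univ. Press, 2010.

\bibitem[Hi1]{Hi1} N. Hitchin, {\it Instantons, Poisson structures and
generalized K\"ahler geometry}, Comm. Math. Phys. 265 (2006).

\bibitem[Hi2]{Hi2} N. Hitchin, {\it Bihermitian metrics on Del Pezzo surfaces},
J. Symplectic Geom. 5 (2007).

\bibitem[La]{La} A. Lamari, {\it Courants k\"ahl\'eriens et surfaces compactes},
Ann. Inst. Fourier 49 (1999).

\bibitem[Li]{Li} X. Li, {\it On classification of Class VII surfaces},
arXiv:2612.13323.

\bibitem[Na]{Na} I. Nakamura, {\it On surfaces of class VII$_0$ with curves},
Invent. Math. 78 (1984).

\bibitem[OA]{OA} OpenAI, {\it Global spherical shells on minimal surfaces of
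class VII}, preprint, September 2026.

\bibitem[SU]{SU} J. Streets, Y. Ustinovskiy, {\it Classification of generalized
K\"ahler--Ricci solitons on complex surfaces}, Comm. Pure Appl. Math. 74 (2021).

\bibitem[Te]{Te} A. Teleman, {\it The pseudo-effective cone of a non-K\"ahlerian
surface and applications}, Math. Ann. 335 (2006).

\bibitem[TW]{TW} V. Tosatti, B. Weinkove, {\it The complex Monge--Amp\`ere
equation on compact Hermitian manifolds}, J. Amer. Math. Soc. 23 (2010).

\end{thebibliography}
\end{document}
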